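\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{icor}[itheorem]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Question}{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\ft}{\mathfrak t}
\newcommand{\la}{\lambda}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lt}{\operatorname{in}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\step}[1]{\smallskip\noindent\fbox{#1}\ }

\title{Hyperk\"ahler metrics in the Coulomb context}
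\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every conical symplectic singularity is a hyperk\"ahler cone. The main step shows that a K-semistable symplectic cone is always K-polystable.

This applies to the Coulomb branch of Braverman--Finkelberg--Nakajima for every gauge group and matter representation with positive monopole grading. Using the Gelfand--Tsetlin subalgebra of the quantization, we show that the metric scales according to this grading. We also construct hyperk\"ahler metrics on all mass deformations and flavor resolutions of these branches, and these metrics are complete whenever the variety is smooth.

Finally, we deduce that every conical symplectic resolution has a complete hyperk\"ahler metric, and that every Fano contact manifold is K\"ahler--Einstein.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=\Spec R$ be a normal complex affine variety of dimension $n=2d>0$. Suppose that its smooth locus carries a symplectic form $\omega$ which extends regularly to a resolution. Assume that $R$ is non-negatively graded with $R_0=\C$, and that $\omega$ is homogeneous of positive degree. We rescale the grading so that this degree is $1$, and write $E$ for its Euler derivation. Such an $X$ is a {\bf conical symplectic variety}.

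The Coulomb branches of \cite{BFN} supply many examples. Webster \cite{Web} studies their quantizations as rings of difference operators containing a large commutative subalgebra, the Gelfand--Tsetlin subalgebra. In physics, a Coulomb branch is first of all a hyperk\"ahler space. The construction of \cite{BFN} gives one complex structure and its holomorphic symplectic form, but no metric. This leaves a basic question.

\begin{Question}
Does a Coulomb branch, or more generally a conical symplectic variety, carry a hyperk\"ahler metric?
\end{Question}

\subsection{Symplectic cones}
By a hyperk\"ahler metric on a holomorphic symplectic manifold we mean one for which $I$ is the given complex structure and $\omega_J+i\omega_K=\omega$. Write $H_h$ for the Hamiltonian vector field of a function $h$.

\begin{itheorem}[Th.~\ref{th:cone}]\label{A}
Let $X$ be a conical symplectic variety. There is $h\in R_1$ such that $\xi=E+H_h$ defines a positive grading, the cone $(X,\xi)$ is K-polystable, and the smooth locus of $X$ has a hyperk\"ahler cone metric whose dilations are generated by $\xi$.
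\end{itheorem}

The correction $H_h$ cannot be omitted. The surface $xy=z^k$ has many gradings with $\deg z=1$, and only the one with $\deg x=\deg y$ comes from its flat metric.

The theory of K-stability degenerates $X$ in two steps to a Ricci-flat cone $X_0$, and we must show that both degenerations are trivial. The difficulty lies in the second step, where the leading term of $\omega$ can be a degenerate form. We show that the orders of vanishing of $\omega$ then split the tangent bundle of $X_0$ into parallel symplectic summands. We lift the dilation of one summand to $X$ and use it to remove that order of vanishing.

\subsection{Coulomb branches}
Let $G$ be a connected reductive group and $N$ a representation of $G$. For a cocharacter $\la$, put
\begin{equation}\label{eq:Delta}
\Delta(\la)=\tfrac12\sum_{\chi}|\chi(\la)|-\sum_{\alpha>0}|\alpha(\la)|,
\end{equation}
where $\chi$ runs over the weights of $N$, with multiplicity, and $\alpha$ over the positive roots. We call $(G,N)$ {\bf conical} if $\Delta(\la)>0$ for all $\la\ne0$. These are the ``good or ugly'' theories of the physics literature.

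\begin{itheorem}[Ths.~\ref{th:grading} \& \ref{th:mass}]\label{B}
Let $(G,N)$ be conical, with Coulomb branch $\M$.
\begin{enumerate}
\item The smooth locus of $\M$ has a hyperk\"ahler cone metric whose dilations are given by the monopole grading.
\item For every mass parameter $m$ and flavor cocharacter $\nu$, the smooth locus of the deformed and partially resolved Coulomb branch $\M_{m,\nu}$ has a hyperk\"ahler metric. It is complete if $\M_{m,\nu}$ is smooth.
\end{enumerate}
\end{itheorem}

We do not treat non-conical theories, or the metrics expected at finite gauge coupling.

\subsection{Resolutions and contact manifolds}
Theorem \ref{A} has two consequences outside gauge theory. The first extends the existence of Kronheimer's metrics \cite{Kr} on minimal resolutions of Kleinian singularities to all dimensions.

\begin{itheorem}[Th.~\ref{th:res}]
Every projective symplectic resolution of a conical symplectic variety has a complete hyperk\"ahler metric.
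\end{itheorem}

\begin{icor}[Th.~\ref{th:contact}]
Every Fano contact manifold admits a K\"ahler--Einstein metric.
\end{icor}

\subsection{Earlier work}
Metrics on Coulomb branches have been obtained by identifying them with spaces that were already known to be hyperk\"ahler, such as hypertoric varieties \cite{BD} and bow varieties \cite{NT}. Bielawski and Foscolo \cite{BF} propose a twistor construction in greater generality.

The closest precedent for Theorem \ref{A} is the work of Namikawa and Odaka \cite{NO}. They use Donaldson--Sun theory to show that a singularity of a smoothable projective symplectic variety is a hyperk\"ahler cone, and they treat the general case conditionally on an extension of that theory. The idea of comparing a symplectic singularity with its two-step degeneration by a rigidity argument is theirs.

A recent preprint of Xu and Zhuang \cite{XZ3}, which we cite from memory, shows that the first, K-semistable, degeneration preserves symplectic forms, and deduces Kaledin's conjecture that symplectic singularities are formally conical. We therefore claim no novelty for Proposition \ref{prop:semi}. We prove it so that nothing here depends on that preprint. The polystable step, Proposition \ref{prop:poly}, is the main new ingredient.

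Proposition \ref{prop:bochner} is a conical version of the singular Bochner principles of \cite{GGK,DGP}. The trace in Section \ref{sec:trace} is the sphere trace of \cite{DFPY,GO}, which has also been studied mathematically by Klyuev and by K.~Zhang. Only its use to identify the grading is ours.

\section{Generalities on Ricci-flat cones}

\subsection{Cones and degenerations}
A {\bf cone} $(X,\xi)$ will mean an affine klt variety $X=\Spec R$ of dimension $n\ge2$, with a nowhere vanishing $n$-form $\Omega$ on its smooth locus, and with a grading $R=\bigoplus_{m\in\R_{\ge0}}R_m$ such that $R_0=\C$. Here $\xi$ is the Euler derivation of the grading. The form $\Omega$ is homogeneous of positive degree, since all units are constant. We normalize $\xi$ so that this degree is $n/2$. Conical symplectic varieties are cones, with $\Omega=\omega^d$.

The field $\xi$ generates an algebraic torus, and a character of this torus is determined by its value on $\xi$. Let $o$ be the vertex of $X$, and let $X^\circ$ be the smooth locus with $o$ removed. By normality, a homogeneous holomorphic tensor field on $X^\circ$ is algebraic. The tensor fields of a given type and degree form a finite-dimensional space.

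A {\bf degeneration} of $(X,\xi)$ is a decreasing multiplicative $\Z$-filtration $F^\bullet R$ by graded subspaces, finite on each $R_m$, such that the Rees algebra $\bigoplus_kt^{-k}F^kR$ is finitely generated and $R^0=\gr R$ is a normal domain. The spectrum of the Rees algebra is a flat family $\X\to\A^1$. It equals $X\times\C^*$ over $t\ne0$, and its central fiber is $X_0=\Spec R^0$. The filtration degree defines a vector field $\eta$ on $X_0$ commuting with $\xi$.

Let $\U\subset\X$ be the locus where the family is smooth. Its complement has codimension at least $2$. A nonzero tensor field $s$ on $X^\circ$ can be written uniquely as $t^k\tilde s$, where $\tilde s$ is a regular relative tensor field on $\U$ with nonzero restriction to $X_0$. This restriction is the {\bf leading term} $\lt(s)$, and it has $\eta$-weight $k$. If $s$ is homogeneous, then $\lt(s)$ has the same degree. Since $X_0$ is irreducible, $\lt(\Omega)$ vanishes nowhere. A derivation of $R$ preserves the filtration exactly when it is regular on $\U$.

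\subsection{Results from K-stability}
We use K-stability only through the next two theorems.

\begin{Theorem}\label{th:alg}
Let $(X,\xi)$ be a cone.
\begin{enumerate}
\item \cite{LX,XZ1,XZ2} The normalized volume of valuations centered at $o$ has a minimizer $v$, unique up to scaling. The ring $\gr_vR$ is finitely generated. With its grading by $v$, its spectrum is a K-semistable Fano cone, and in particular is klt.
\item \cite{LX} The cone is K-semistable if and only if the valuation defined by $\xi$ is the minimizer. The normalized volume of this valuation depends only on the Hilbert series and the degree of $\Omega$.
\item \cite{LWX} If $(X,\xi)$ is K-semistable, it has a degeneration to a K-polystable cone $(X_0,\xi)$.
\end{enumerate}
\end{Theorem}

Choose homogeneous generators $z_j$ of $R$, of degrees $w_j>0$. The resulting embedding of $X$ gives a Euclidean metric $g_e$. Let $\delta$ be the minimum of $1$ and the Euclidean distance to $X\setminus X^\circ$.

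\begin{Theorem}[\cite{Li,Ng}]\label{th:metric}
Let $(X,\xi)$ be a K-polystable cone, and let $T$ be a torus acting on $X$ with $\xi\in\operatorname{Lie}T$. There is a function $r$, invariant under the compact form of $T$, with the following properties.
\begin{enumerate}
\item The function $\log r$ is plurisubharmonic. The flow of $\xi$ for real time $s$ multiplies $r^2$ by $e^s$, and $r^2$ is bounded above and below by positive multiples of $\sum_j|z_j|^{1/w_j}$.
\item On $X^\circ$, the function $r^2$ is smooth, and it is the potential of a K\"ahler cone metric $g$ whose volume form is a constant multiple of $\Omega\wedge\bar\Omega$. In particular, $g$ is Ricci-flat.
\item On $S=\{r=1\}\cap X^\circ$ we have $C^{-1}\delta^Cg_e\le g\le C\delta^{-C}g_e$ for some $C$.
\end{enumerate}
\end{Theorem}

The existence of a weak solution is the Yau--Tian--Donaldson theorem for Fano cones \cite{Li}, proved for isolated singularities in \cite{CS}. Smoothness is the main theorem of \cite{Ng}. The upper bound in (3) is the Laplacian estimate by which smoothness is proved there, a transverse form of \cite[App.~B]{BBEGZ}. The lower bound then follows from the volume equation.

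With our normalization, the Levi-Civita connection satisfies $\nabla\xi=\frac12\operatorname{id}$.

\subsection{The Bochner principle}

\begin{Proposition}\label{prop:bochner}
In the situation of Theorem \ref{th:metric}, let $s$ be a nonzero holomorphic section of $(T^*X^\circ)^{\otimes p}\otimes(TX^\circ)^{\otimes q}$ of degree $m$. Then $2m\ge p-q$. If equality holds, then $s$ is parallel.
\end{Proposition}

\begin{proof}
In this proof, $\Delta$ is the Laplacian of $g$.

\step{An estimate near the singular set.}
Let $f_j$, of degrees $m_j$, be homogeneous generators of the ideal of $Z=X\setminus X^\circ$. For large $M$, the function
\[\Psi=\tfrac1M\log\sum_j|f_j|^{M/m_j}\]
is plurisubharmonic, and is $C^2$ on $X^\circ$. The function $\psi=\Psi-\log r^2$ is invariant under dilation. After subtracting a constant from $\Psi$, we have $\psi\le0$. Put $S_k=S\cap\{-2k\le\psi\le-k\}$. We claim that
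\begin{equation}\label{eq:flux}
\int_{S_k}\bigl(|\Delta\psi|+k^{-1}|\nabla\psi|^2\bigr)\longrightarrow0\qquad(k\to\infty).
\end{equation}

Let $\Theta=(dd^cr^2)^{n-1}$. The function $r^2$ is locally bounded and $Z$ has codimension at least $2$. Hence $\Psi$ is locally integrable against $\Theta$ and against the measure $\mathsf m=dd^c\Psi\wedge\Theta$; apply \cite[III.4.5]{Dem} on $X\times\C$. In particular, $\mathsf m(Z)=0$.

Choose a smooth convex function $\kappa$ which is constant on $(-\infty,-3]$, is the identity on $[-\frac12,0]$, and has $\kappa''>0$ on $[-2,-1]$. The functions $\Psi_k=\log r^2+k\kappa(\psi/k)$ decrease to $\Psi$. They are plurisubharmonic on $X\setminus\{o\}$, because
\[dd^c\Psi_k=\kappa'\,dd^c\Psi+(1-\kappa')\,dd^c\log r^2+k^{-1}\kappa''\,d\psi\wedge d^c\psi .\]
By monotone convergence, $dd^c\Psi_k\wedge\Theta$ converges weakly to $\mathsf m$. Since $\mathsf m(Z)=0$, its mass on $\{\psi\le-k,\ 1\le r\le2\}$ tends to zero. On $S_k$, the displayed formula bounds the integrand of \eqref{eq:flux} by a fixed multiple of $\Delta\Psi_k$. Homogeneity now gives \eqref{eq:flux}.

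\step{The Bochner formula.}
The norm $|s|$ is homogeneous in $r$ of degree $e=2m-p+q$. Suppose that $e\le0$, and put $F=|s|^2r^{-2e}$. Since $g$ is Ricci-flat, $\Delta|s|^2=2|\nabla s|^2$, and $\log|s|$ is subharmonic. Thus $\log F$ is subharmonic. The dilation-invariant function $u=\log(1+F)$ satisfies
\[\Delta u=\frac F{1+F}\,\Delta\log F+\frac F{(1+F)^2}\,|\nabla\log F|^2\ge0\]
where $s\neq0$.

Since $s$ is algebraic, Theorem \ref{th:metric}(3) and the \L ojasiewicz inequality give $0\le u\le C(1-\psi)$ on $S$. Let $\beta$ be a smooth increasing function which is $0$ on $(-\infty,-2]$ and $1$ on $[-1,0]$. Then $\beta(\psi/k)$ has compact support in $S$, and
\[\int_S\beta(\psi/k)\,\Delta u=\int_Su\,\Delta\bigl(\beta(\psi/k)\bigr)\le C'k\int_{S_k}\bigl(k^{-1}|\Delta\psi|+k^{-2}|\nabla\psi|^2\bigr).\]
The right side tends to zero by \eqref{eq:flux}, so $\Delta u=0$. Therefore $F$ is constant and $\Delta\log F=0$. As $\Delta\log r>0$, this forces $e=0$. Then $|s|$ is constant, and so $\nabla s=0$.
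\end{proof}

\begin{Corollary}\label{cor:weights}
On a K-semistable cone, every nonzero homogeneous $2$-form has degree at least $1$.
\end{Corollary}

\begin{proof}
Apply Proposition \ref{prop:bochner} to its leading term in the degeneration of Theorem \ref{th:alg}(3).
\end{proof}

\section{The symplectic case}

In this section, $(X,\xi)$ is a cone of dimension $2d$ with a symplectic form $\omega$ of degree $1$. We put $\theta=\iota_\xi\omega$, so that $d\theta=\omega$, and define $H_h$ by $\iota_{H_h}\omega=-dh$. A symplectic vector field $V$ commuting with $\xi$ preserves $\theta$. It therefore equals $H_h$ for the function $h=\theta(V)\in R_1$.

\subsection{The exponents of a degeneration}
Fix a degeneration of $X$. The local ring of $\X$ at the generic point of $X_0$ is a discrete valuation ring with uniformizer $t$. Over this ring there is a basis $e_1,e_1',\dots,e_d,e_d'$ of relative $1$-forms such that
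\begin{equation}\label{eq:smith}
\omega=\sum_{i=1}^dt^{a_i}\,e_i\wedge e_i',\qquad a_1\le\dots\le a_d .
\end{equation}
We call the integers $a_i$ the {\bf exponents} of the degeneration. They are independent of the basis, since $\lt(\omega^j)$ has $\eta$-weight $a_1+\dots+a_j$.

\begin{Lemma}\label{lem:one}
If all exponents are equal, then $(X,\xi,\omega)\cong(X_0,\xi,\lt(\omega))$.
\end{Lemma}

\begin{proof}
Let $a$ be the common exponent. The relative form $t^{-a}\omega$ is nondegenerate on $\U$, so $\omega_0=\lt(\omega)$ is symplectic. The field $\eta-a\xi$ preserves $\omega_0$ and commutes with $\xi$. It is therefore the Hamiltonian field of a function $h_0\in R^0_1$, which has $\eta$-weight $a$.

Lift $h_0$ to $h\in F^aR_1$. Then $D=a\xi+H_h$ is regular on $\U$ and restricts to $\eta$ on $X_0$. So $D$ preserves each $R_m$ and acts on $\gr^kR_m$ by the scalar $k$. Its eigenspaces split the filtration, and this gives an isomorphism of graded algebras $R\cong R^0$. Since $L_D\omega=a\omega$, the isomorphism identifies $\omega$ with $\omega_0$.
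\end{proof}

\subsection{The semistable step}

\begin{Proposition}\label{prop:semi}
A conical symplectic variety $X$ has a grading $\xi$, commuting with $E$, such that $\omega$ has $\xi$-degree $1$ and $(X,\xi)$ is K-semistable.
\end{Proposition}

\begin{proof}
Let $v$ be the minimizer of Theorem \ref{th:alg}(1). By uniqueness, it is invariant under the torus generated by $E$. Put $X_1=\Spec\gr_vR$. Let $\xi$ be the grading by $v$, and let $T$ be the torus that it generates.

Choose $E$-homogeneous generators of $R$ whose initial forms generate $\gr_vR$. The ideal of $X_1$ is then the initial ideal of the ideal of $X$, for the weights that $v$ gives these generators. The Gr\"obner fan is rational, so every rational element of $\operatorname{Lie}T$ close to $\xi$ gives the same initial ideal. Thus a multiple $\eta$ of any such element arises from a degeneration of $(X,E)$ to $X_1$.

In particular, $X_1$ has a nowhere vanishing volume form. Let $\kappa$ be its $T$-character, and normalize $\xi$ so that $\kappa(\xi)=d$. Let $\Xi$ be the finite set of $T$-characters occurring in $2$-forms on $X_1$ of $E$-degree $1$. By Corollary \ref{cor:weights}, every $\chi\in\Xi$ satisfies $d\cdot\chi(\xi)\ge\kappa(\xi)$, and equality holds only if $d\cdot\chi=\kappa$. If the ray of $\eta$ is close enough to that of $\xi$, the same statement holds with $\eta$ in place of $\xi$.

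For a character $\chi$ occurring in $\lt(\omega)$, we now have
\[\kappa(\eta)\le d\cdot\chi(\eta)=d\cdot a_1\le a_1+\dots+a_d=\kappa(\eta).\]
So all exponents are equal, and $\lt(\omega)$ is a $T$-eigenvector of $\xi$-degree $1$. Lemma \ref{lem:one}, applied to the grading $E$, identifies $X$ with $X_1$.
\end{proof}

\subsection{The polystable step}
We use the pull-back of Kebekus \cite{Keb}. For any morphism between klt varieties, forms on the smooth locus of the target pull back to forms on the smooth locus of the source. This pull-back is functorial, and it is the usual one over the smooth locus of the target.

\begin{Proposition}\label{prop:poly}
If $(X,\xi)$ is K-semistable, then it is K-polystable.
\end{Proposition}

\begin{proof}
Among the degenerations of $(X,\xi)$ to K-polystable cones $(X_0,\xi)$, choose one with the fewest distinct exponents. By Lemma \ref{lem:one}, it is enough to show that there is only one. Suppose not, and let $b'<b$ be the two largest distinct exponents. Give $X_0$ the metric of Theorem \ref{th:metric} for the torus generated by $\xi$ and $\eta$.

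\step{The tangent bundle of $X_0$ splits.}
For each exponent $a$, let $j=\#\{i:a_i<a\}$, and put
\[\Phi_a=\lt(\omega^j),\qquad\Phi_a'=\lt(\omega^{j+1}).\]
The leading term of $\omega^j$ is a $2j$-form of degree $j$, so all these forms are parallel by Proposition \ref{prop:bochner}. By \eqref{eq:smith}, up to nonzero constants,
\[\Phi_a=\bigwedge_{a_i<a}e_i\wedge e_i',\qquad\Phi_a'=\Phi_a\wedge\sum_{a_i=a}e_i\wedge e_i'\]
at the generic point of $X_0$.

The kernels $K_a$ of the $\Phi_a$ thus form a decreasing flag of parallel subbundles. Taking orthogonal complements gives a parallel decomposition
\[TX_0^\circ=\bigoplus_aT_a,\qquad K_a=\bigoplus_{c\ge a}T_c .\]
Each $T_a$ carries a parallel nondegenerate $2$-form $\omega_a$, which agrees on $K_a$ with $\sum_{a_i=a}e_i\wedge e_i'$. The decomposition is $\eta$-invariant, and $\omega_a$ has $\eta$-weight $a$.

Locally, $X_0^\circ$ is a product of K\"ahler manifolds with tangent bundles $T_a$. Write $x_a$ for coordinates on these factors, and decompose $\xi=\sum\xi_a$. The derivative $\nabla\xi_a$ is half the projection onto $T_a$. Hence the $\xi_a$ are commuting holomorphic vector fields, $\xi_a$ depends only on $x_a$, and $L_{\xi_a}\omega_c=\delta_{ac}\omega_a$.

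The flow of $\xi_a$ for complex time $s$ multiplies $|\xi_a|^2$ by $e^{\operatorname{Re}s}$ and fixes $|\xi_c|^2$ for $c\ne a$. For $\operatorname{Re}s\le0$ it therefore preserves the bounded set $\{r\le1\}$, so the operators $e^{s\xi_a}$ are uniformly bounded on each $R_m^0$. It follows that $\xi_a$ is diagonalizable on $R^0$, with non-negative real eigenvalues. Put
\[\zeta=\sum_aa\,\xi_a .\]

\step{The field $\eta-\zeta$ lifts to $X$.}
Let $\mathfrak p$ be the space of vector fields on $X_0$ which commute with $\xi$ and preserve every $\Phi_a$ and $\Phi_a'$. It contains $\eta-\zeta$. We claim that the map
\[\mathfrak p\to R_1^0,\qquad V=\sum_aV_a\longmapsto\sum_a\omega_a(\xi_a,V_a),\]
is injective, where $V_a$ is the component of $V$ in $T_a$.

A field $V\in\mathfrak p$ preserves the foliations $K_a$, so $V_a$ depends only on the $x_c$ with $c\le a$. It also preserves $\Phi_a'$, so $\iota_{V_a}\omega_a$ is closed along the $a$-th factor. Suppose that $V\ne0$ lies in the kernel, and let $a$ be maximal with $V_a\ne0$. Then $\omega_a(\xi_a,V_a)$ is independent of $x_a$. Cartan's formula along the $a$-th factor gives $L_{\xi_a}(\iota_{V_a}\omega_a)=0$, that is, $[\xi_a,V_a]=-V_a$.

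Put $\xi'=\xi-\xi_a$. Since $[\xi,V_a]=0$, we get
\[V_a=[\xi',V_a]=\nabla_{\xi'}V_a=M\xi',\qquad M=\nabla V_a|_{T_a^\perp}.\]
In product coordinates, $M$ is the matrix of the derivatives $\partial V_a/\partial x_c$ with $c\ne a$. It is therefore a holomorphic endomorphism of degree $0$, and so it is parallel by Proposition \ref{prop:bochner}. Consequently
\[V_a=\nabla_{\xi'}(M\xi')=\tfrac12M\xi'=\tfrac12V_a,\]
a contradiction. This proves the claim.

Now consider $\mathfrak h=\{H_h:h\in R_1\}$, which has dimension $\dim R_1=\dim R_1^0$. The leading terms of its elements span a space of the same dimension. They lie in $\mathfrak p$, because $H_h$ preserves every $\omega^j$. By the claim, they span all of $\mathfrak p$. Since $\eta-\zeta$ has $\eta$-weight $0$, there is $D_1\in\mathfrak h$ which preserves the filtration and induces $\eta-\zeta$ on $R^0$.

\step{The field $\xi_b$ lifts to $X$.}
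Let $B^0\subset R^0$ be the kernel of $\xi-\xi_b$. The $\zeta$-eigenvalues on $R_m^0$ are at most $bm$, and the eigenspace for $bm$ is $B^0_m$. Let $R_m^{(\ell)}$ be the generalized $\ell$-eigenspace of $D_1$ in $R_m$. Then $\gr^kR_m^{(\ell)}$ lies in the $\zeta$-eigenspace for $k-\ell$, so it vanishes when $k-\ell>bm$. It follows that
\[B=\bigoplus_{k-\ell=bm}F^kR\cap R_m^{(\ell)}\]
is a subalgebra of $R$ which taking leading terms maps isomorphically onto $B^0$. Let $\jmath\colon B^0\to B$ be the inverse.

The eigenvalues of $\xi-\xi_b$ are non-negative, so the projection $R^0\to B^0$ is an algebra map. It defines a morphism $p\colon X_0\to X_0$. Composing the projection with $\jmath$ defines a morphism $q\colon X\to X_0$. Sending $f\in B^0$ of $\eta$-weight $k$ to $t^{-k}\jmath(f)$ defines a morphism $\X\to X_0$. It restricts to $q$ at $t=1$ and to $p$ at $t=0$.

Put $\theta_b=\iota_{\xi_b}\omega_b$. We have $p^*\theta_b=\theta_b$. To see this, choose a one-parameter subgroup $\sigma$ of the torus generated by $\xi-\xi_b$, close to the ray of this field. Its action extends to a morphism $\A^1\times X_0\to X_0$ which equals $p$ over $0$. The pull-back of $\theta_b$ restricts to $\theta_b$ on each slice over $\C^*$, and hence also on the slice over $0$.

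Let $\vartheta=q^*\theta_b$, a $1$-form of degree $1$ on $X$. Since $\theta_b$ has $\eta$-weight $b$, its pull-back to $\U$ has relative part $t^{-b}\vartheta$. So $t^{-b}\vartheta$ is regular on $\U$ and restricts to $\theta_b$ on $X_0$. Define a vector field $D$ of degree $0$ on $X$ by
\[\iota_D\omega=\vartheta .\]
As $b$ is the largest exponent, \eqref{eq:smith} shows that $D$ is regular along $X_0$. It also shows that the restriction of $D$ to $X_0$ lies in $K_b=T_b$ and contracts $\omega_b$ to $\theta_b$. Thus $D$ preserves the filtration and induces $\xi_b$.

The map $q$ intertwines $D_1$ with $\eta-\zeta$, which preserves $\theta_b$. So $D_1$ preserves both $\vartheta$ and $\omega$, and therefore commutes with $D$. Hence $D$ preserves $B$, and $q$ intertwines $D$ with $\xi_b$. In particular, $L_D\vartheta=\vartheta$.

\step{The exponent $b$ can be removed.}
Put $\omega'=d\vartheta$. We have
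\[L_D\omega=\omega',\qquad L_D\omega'=\omega',\qquad\omega'=t^b\bigl(\omega_b+O(t)\bigr).\]
Consider the algebraic group generated by $D$ in the group of graded automorphisms of $R$ preserving the filtration. It fixes $\omega-\omega'$ and acts on $\omega'$ by a nontrivial character. It therefore contains a one-parameter subgroup which fixes $\omega-\omega'$ and acts on $\omega'$ with nonzero weight.

After replacing $t$ by a root of $t$, which multiplies all exponents by a positive integer, we may assume that this weight is $b-b'$. Shift the filtration on each weight space of the subgroup by the negative of its weight. This gives a new degeneration with the same family $\X$ and the same central fiber. In it, $\omega$ is represented by
\[(\omega-\omega')+t^{b'-b}\omega'=\sum_{a_i\le b'}t^{a_i}e_i\wedge e_i'+t^{b'}\omega_b+O(t^{b'+1}).\]
The exponents below $b'$ are unchanged. All the others now equal $b'$, since $\omega_{b'}+\omega_b$ is nondegenerate on $K_{b'}$. This contradicts the choice of the degeneration.
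\end{proof}

\subsection{The metric}

\begin{Theorem}\label{th:cone}
Let $X$ be a conical symplectic variety, and let $A$ be a torus of graded symplectic automorphisms of $X$. There is an $A$-invariant $h\in R_1$ such that $(X,\xi)$ is a K-polystable cone for $\xi=E+H_h$. The smooth locus of $X$ has a hyperk\"ahler cone metric with dilation field $\xi$, invariant under the compact form of the torus generated by $A$, $E$ and $\xi$. Its radius function satisfies the bounds in Theorem \ref{th:metric}(1).
\end{Theorem}

\begin{proof}
If $X$ is smooth, it is equivariantly a symplectic vector space. We take the grading with all coordinates of degree $\frac12$, and the flat metric. So assume that $X^\circ$ is the whole smooth locus.

Take $\xi$ from Proposition \ref{prop:semi}. The graded automorphisms of $(X,E)$ which rescale $\omega$ form a linear algebraic group. Its maximal tori are conjugate, so we may assume that $A$, $E$ and $\xi$ belong to one torus $T$. The field $\xi-E$ is symplectic, and so equals $H_h$ for an $A$-invariant $h\in R_1$.

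By Proposition \ref{prop:poly}, the cone $(X,\xi)$ is K-polystable. Let $g$ be the metric of Theorem \ref{th:metric} for $T$. By Proposition \ref{prop:bochner}, $\omega$ is parallel.

Write $\operatorname{Re}\omega=g(J'\cdot,\cdot)$. Then $J'$ is parallel, skew and invertible, and it anticommutes with $I$. The positive operator $P=(-J'^2)^{1/2}$ is parallel and commutes with $I$ and $J'$. So the metric $g'=g(P\cdot,\cdot)$ is hyperk\"ahler, with $J=P^{-1}J'$ and holomorphic symplectic form $\omega$. It has the same Levi-Civita connection as $g$. Hence it is again a cone metric with dilation field $\xi$, and its radius is comparable to $r$. The operator $P$ does not change when $\omega$ is multiplied by a phase, so $g'$ is invariant under the compact form of $T$.
\end{proof}

\subsection{Quotients}
Keep this notation, and let $\mu\colon X\to\mathfrak a^*$ be the homogeneous moment map for $A$. Fix $m\in\mathfrak a^*$ and a character $\nu$ of $A$. Let $W\subset\mu^{-1}(m)$ be the set of $\nu$-stable points which are smooth in $X$ and have trivial stabilizer.

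\begin{Lemma}\label{lem:quot}
The holomorphic symplectic manifold $W/A$ has a hyperk\"ahler metric. It is complete if every $\nu$-semistable point of $\mu^{-1}(m)$ lies in $W$.
\end{Lemma}

\begin{proof}
Choose the generators $z_j$ to be $A$-eigenvectors, with characters $\chi_j$. For a smooth point $x$ with trivial stabilizer, consider the function
\[s\longmapsto r^2(e^sx)-\nu(s)\]
on the real span of the cocharacters of $A$. It is strictly convex. Its first term is comparable to $\sum_j|z_j(x)|^{1/w_j}e^{\chi_j(s)/w_j}$. So it has a critical point exactly when $\nu$ is interior to the cone spanned by the $\chi_j$ with $z_j(x)\ne0$, that is, when $x$ is stable.

The critical points form a level set of the real moment map for the compact form of $A$. Thus $W/A$ is a hyperk\"ahler quotient by a free action of this compact group, and it is hyperk\"ahler by \cite{HKLR}.

The function $r$ on the level set descends to a $1$-Lipschitz function on $W/A$. Under the last hypothesis, $W/A$ is projective over the affine quotient of $\mu^{-1}(m)$. Invariant polynomials are bounded where $r$ is bounded, so $r$ is proper on $W/A$. This gives completeness.
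\end{proof}

\section{Coulomb branches}

Fix a conical pair $(G,N)$, and let $\ft$ be the Lie algebra of a maximal torus of $G$. Let $\M=\Spec R$ be the Coulomb branch of \cite{BFN}. In the monopole grading $E$, linear functions on $\ft$ have degree $1$, the undressed monopole operator of charge $\la$ has degree $\Delta(\la)$, and $\omega$ has degree $1$. By Bellamy's theorem \cite{Bel}, $\M$ has symplectic singularities. It is therefore a conical symplectic variety.

\subsection{Gelfand--Tsetlin subalgebras and the grading}\label{sec:trace}
Let $U$ be the quantized Coulomb branch at $\hbar=1$, with all flavor parameters zero in the conventions of \cite{BFN}. It has a filtration by finite-dimensional subspaces $U_{\le m}$, with associated graded $R$. We use its realization by difference operators, which underlies its structure as a principal Galois order in \cite[\S4]{Web}.

By \cite[\S\S4--5]{BFN}, each $a\in U$ is a finite sum $\sum_\la a_\la(x)\,\mathsf r^\la$, indexed by cocharacters. The coefficients $a_\la$ are rational functions on $\ft$, and the Gelfand--Tsetlin subalgebra consists of the invariant polynomials placed in the term $\la=0$. We have
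\[\mathsf r^\la f(x)=f(x+\la)\,\mathsf r^\la,\qquad\mathsf r^\la\mathsf r^{-\la}=P_\la(x):=\prod_\chi\prod_j(\chi(x)+j),\]
where $j$ runs over the elements of $\frac12+\Z$ between $0$ and $\chi(\la)$. We need two further facts.

First, $a_\la$ has poles only on the hyperplanes $\alpha(x)\in\Z$, and these poles are at most simple. Their location follows from equivariant localization. For $N=0$ they are simple because the subtorus annihilated by an affine root fixes only points and projective lines in the affine Grassmannian. For general $N$, add a flavor parameter scaling $N$ and embed in the algebra for $N=0$. This multiplies $a_\la$ by linear forms which involve the new parameter, and so cancels no poles. Then specialize the parameter to zero.

Second, each $U_{\le m}$ is preserved by the antilinear map
\[\rho(a)=\sum_\la\epsilon(\la)\,\overline{a_\la(-\bar x)}\,\mathsf r^{-\la},\qquad\epsilon(\la)=(-1)^{\sum_\chi\max(-\chi(\la),0)+\sum_{\alpha>0}\alpha(\la)} .\]
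Indeed, $\rho$ is composed of complex conjugation, the Chevalley involution of $G$, the isomorphism of \cite[\S6(viii)]{BFN} between the algebras for $N^*$ and $N$, and the action of a sign character of $\pi_1(G)$.

\begin{Lemma}\label{lem:sym}
For $h\in R_1$, the eigenvalues of $H_h$ on each $R_m$, counted with multiplicity, are symmetric about $0$.
\end{Lemma}

\begin{proof}
Define
\[\Tr(a)=\int_{i\ft_\R}a_0(x)\,w(x)\,|dx|,\qquad w(x)=\frac{\prod_{\alpha}\sin\pi\alpha(x)}{\prod_\chi\cos\pi\chi(x)},\]
where the numerator is a product over all roots. The numerator cancels the poles of $a_0$. The weight $w$ decays like $e^{-2\pi\Delta(\operatorname{Im}x)}$, so the integral converges because $(G,N)$ is conical.

The integrand of $\Tr(ab)$ is $\sum_\la a_\la(x)b_{-\la}(x+\la)P_\la(x)w(x)$. The term indexed by $\la$ is holomorphic wherever $\operatorname{Re}x$ lies on the segment from $0$ to $-\la$. Indeed, $P_\la$ cancels the zeros of the cosines there, and the double zeros of the numerator of $w$ cancel the poles of $a_\la$ and $b_{-\la}$. Shifting the contour by $-\la/2$ gives
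\begin{equation}\label{eq:trace}
\Tr(ab)=\sum_\la\int_{i\ft_\R}a_\la(y-\tfrac\la2)\,b_{-\la}(y+\tfrac\la2)\,w_\la(y)\,|dy|,
\end{equation}
where $w_\la(y)=(P_\la w)(y-\frac\la2)$.

On $i\ft_\R$, the factor of $w_\la$ coming from a weight $\chi$ is real, with sign $(-1)^{\max(-\chi(\la),0)}$. The factor coming from a pair of roots $\pm\alpha$ has sign $(-1)^{\alpha(\la)}$. So $\epsilon(\la)w_\la>0$ almost everywhere, and \eqref{eq:trace} gives
\[\Tr(a\rho(a))=\sum_\la\int_{i\ft_\R}|a_\la(y-\tfrac\la2)|^2\,\epsilon(\la)w_\la(y)\,|dy|>0\qquad(a\ne0).\]
Thus the bilinear form $\Tr(ab)$ is nondegenerate on $U_{\le m}$.

We also have $w_{-\la}=(-1)^{2\Delta(\la)}w_\la$. The sign $(-1)^{2\Delta(\la)}$ is a character of $\pi_1(G)$, and it defines an automorphism $\phi$ of $U$ which acts on $R_m$ by $(-1)^{2m}$. By \eqref{eq:trace}, $\Tr(ab)=\Tr(ba)$ whenever $\phi(a)=a$.

Choose a $\phi$-invariant lift $\tilde h\in U_{\le1}$ of $h$. Then $[\tilde h,\cdot]$ preserves $U_{\le m}$ and is skew for a nondegenerate form. Its spectrum on $U_{\le m}$ is therefore symmetric for every $m$. It induces $\pm H_h$ on $R$, and the lemma follows.
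\end{proof}

\begin{Theorem}\label{th:grading}
The cone $(\M,E)$ is K-polystable, and its smooth locus has a hyperk\"ahler cone metric with dilation field $E$.
\end{Theorem}

\begin{proof}
Let $\xi=E+H_h$ be as in Theorem \ref{th:cone}. By Lemma \ref{lem:sym}, the grading $E-H_h$ has the same Hilbert series as $\xi$. In particular it is positive. It also gives $\omega^d$ the same degree. By Theorem \ref{th:alg}(2), both gradings define minimizers of the normalized volume. These minimizers coincide by Theorem \ref{th:alg}(1). Since the two gradings commute, they are equal, and $H_h=0$.
\end{proof}

\subsection{Flavor parameters}
Let $Q\supset G$ be a connected reductive group acting on $N$, with $G$ normal and $T_F=Q/G$ a torus. The dual torus $A=T_F^\vee$ acts on the Coulomb branch $\M(Q,N)$, with a flat moment map $\mu$ to $\ft_F$. For $m\in\ft_F$ and a cocharacter $\nu$ of $T_F$, put
\[\M_{m,\nu}=\mu^{-1}(m)/\!\!/_\nu A .\]
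These are the deformations and partial resolutions of $\M=\M_{0,0}$ constructed in \cite[\S3]{BFN}.

\begin{Theorem}\label{th:mass}
The smooth locus of $\M_{m,\nu}$ has a hyperk\"ahler metric, which is complete if $\M_{m,\nu}$ is smooth.
\end{Theorem}

\begin{proof}
\step{Reduction to a cone.}
Replace $T_F$ by the smallest subtorus which contains $\nu$ and whose Lie algebra contains $m$. This does not change $\M_{m,\nu}$. Now no nonzero cocharacter of $A$ annihilates both $m$ and $\nu$.

Let $N'$ be the representation of $T_F$ given by $k$ copies of each element of a basis of characters. The function \eqref{eq:Delta} for $(Q,N)$ is positive near the unit sphere of $\ft_\R$, and $N'$ makes a positive contribution away from $\ft_\R$. So $(Q,N\oplus N')$ is conical for large $k$. Let $X$ be its Coulomb branch.

In the abelianized description, passing from $N$ to $N\oplus N'$ multiplies the $A$-weight space of weight $\gamma$ by a monomial in the components of $\mu$. This monomial is multiplicative along the ray $\gamma\in\Z_{\ge0}\nu$. So $\M_{m,\nu}$, with its Poisson structure, is also the reduction of $X$ at $(m,\nu)$.

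\step{The smooth locus.}
Suppose that a cocharacter $\beta$ of $A$ fixes a semistable point of $\mu^{-1}(m)$. Semistability gives $\langle\beta,\nu\rangle=0$. The function $\langle\beta,\mu\rangle$ is locally constant on the $\beta$-fixed locus of each symplectic leaf, and there are finitely many leaves \cite{Ka1}. So it takes finitely many values on $X^\beta$, and by homogeneity it vanishes there. Hence $\langle\beta,m\rangle=0$, and $\beta=0$. Thus all semistable points of $\mu^{-1}(m)$ are stable.

Let $x$ be such a point, lying over a smooth point of $\M_{m,\nu}$. By flatness of $\mu$, the quotient of the stable locus of $X$ is smooth at the image of $x$. The finite stabilizer $A_x$ acts faithfully on $X$ and preserves the volume form, so it acts freely in codimension one. Apply purity of the branch locus to a Luna slice at $x$. It shows that $A_x$ is trivial and that $x$ is a smooth point of $X$. The smooth locus of $\M_{m,\nu}$ is therefore the manifold $W/A$ of Lemma \ref{lem:quot}, and that lemma gives both assertions.
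\end{proof}

\section{The case of symplectic resolutions}

Let $Y\to X$ be a projective symplectic resolution of a conical symplectic variety, and let $L$ be an ample line bundle on $Y$. We use its twistor deformation \cite{Ka2}, in the graded form of \cite[\S2]{BPW}. This is a smooth graded Poisson deformation $t\colon\mathcal Y\to\A^1$ of $Y$, with the following properties.
\begin{itemize}
\item The affinization map $\mathcal Y\to\mathcal V$ is projective and is an isomorphism over $t\ne0$. The ring $\C[\mathcal V]$ is positively graded.
\item The bundle $L$ extends to an ample equivariant line bundle $\mathcal L$.
\item The associated $\C^*$-bundle $\mathcal L^\times$ has a homogeneous symplectic form of positive degree. The action on its fibers has moment map $t$, and the reduction at $0$ is $(Y,\omega)$.
\end{itemize}

\begin{Theorem}\label{th:res}
The symplectic manifold $Y$ has a complete hyperk\"ahler metric.
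\end{Theorem}

\begin{proof}
If $Y=X$, use the flat metric. Otherwise no positive power of $L$ is trivial. We will show that
\[\tilde X=\Spec\tilde R,\qquad\tilde R=\bigoplus_{k\in\Z}H^0(\mathcal Y,\mathcal L^k),\]
is a conical symplectic variety.

\step{$\tilde X$ is symplectic.}
The map $\mathcal Y\to\mathcal V$ is small, and $\mathcal Y$ has a nowhere vanishing volume form. So $\mathcal V$ is terminal, and $\tilde R=\bigoplus_kH^0(\mathcal V,\mathcal O(kD))$ for a Weil divisor $D$. This ring is finitely generated by \cite{BCHM}. Since $\mathcal L$ is ample, $\mathcal L^\times$ is the semistable locus in $\tilde X$ for a generating character of the fiberwise torus. Its complement has codimension at least $2$, because $\tilde R$ is its whole ring of functions.

The volume form of $\tilde X$ is $\Omega_{\mathcal V}\wedge d\log s$, where $s$ is a rational function of weight $1$. Consider an invariant prime divisor on an equivariant resolution of $\tilde X$. Its valuation restricts nontrivially to $\C(\mathcal V)$, since weights of both signs occur in $\tilde R$. It is therefore the Gauss extension of a positive multiple of a divisorial valuation centered on $\mathcal V$. The two valuations have the same log discrepancy, which is positive. So $\tilde X$ has canonical Gorenstein singularities, and it has symplectic singularities by \cite[Th.~6]{Na}.

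\step{$\tilde X$ is conical.}
Choose nonconstant generators $s_j\in H^0(\mathcal L^{k_j})$ of degrees $d_j$. If $k_j=0$, then $d_j>0$. If $k_i>0>k_j$, then $s_i^{-k_j}s_j^{k_i}$ is a function on $\mathcal V$. It is nonconstant, since otherwise a power of $\mathcal L$ would be trivial. So its degree is positive, that is, $d_i/k_i>d_j/k_j$.

We can therefore choose a rational number $c$ with $d_j-ck_j>0$ for all $j$. This defines a positive grading of $\tilde R$, in which the symplectic form has its original degree. Lemma \ref{lem:quot}, applied to $\tilde X$ and the fiberwise torus at level $m=0$, gives a complete hyperk\"ahler metric on $Y$.
\end{proof}

\section{On a conjecture of LeBrun and Salamon}

The conjecture of LeBrun and Salamon \cite{LS} has a Riemannian form, that positive quaternion-K\"ahler manifolds are symmetric. It also has an algebraic form, that Fano contact manifolds are homogeneous. By LeBrun \cite{LeB}, a Fano contact manifold is the twistor space of a positive quaternion-K\"ahler manifold if and only if it is K\"ahler--Einstein. The next theorem therefore shows directly that the two forms are equivalent. We do not address homogeneity itself.

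\begin{Theorem}\label{th:contact}
Every Fano contact manifold $Y$ admits a K\"ahler--Einstein metric.
\end{Theorem}

\begin{proof}
Let $\dim Y=2d-1$, and let $L$ be the contact line bundle, so that $K_Y^{-1}=L^d$. The cone $X=\Spec\bigoplus_kH^0(Y,L^k)$ is a conical symplectic variety, smooth away from its vertex, with $E$ acting on $H^0(L^k)$ by $k$ \cite{Bea}. Take the metric of Theorem \ref{th:cone}, with dilation field $\xi=E+H$. It is enough to show that $H=0$. The link is then a regular Sasaki--Einstein manifold with base $Y$.

The link is a compact $3$-Sasakian manifold. So $Sp(1)$ acts on $X$ by isometries rotating the complex structures, and its standard circle is the Reeb flow \cite[Ch.~13]{BG}. Hence the eigenvalues of $\xi$ lie in $\frac12\Z$, and $2H$ generates a one-parameter subgroup.

The compact form of this subgroup preserves the metric, the form $\omega$ and the dilations. It therefore commutes with $Sp(1)$. The quaternion $j$ acts antiholomorphically, so $f\mapsto\overline{f\circ j}$ is an antilinear automorphism of $R$. It preserves $\xi$-weights and reverses $H$-weights. Thus $\xi+H=E+2H$ has the same spectrum as $\xi-H=E$, and so defines a positive grading.

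Suppose that $H\ne0$. The action generated by $2H$ on $Y$ is then nontrivial. At its source and its sink, the tangent weights have opposite signs and are not all zero. Since $L^d=\det TY$ equivariantly, the action on the fibers of $L$ has weights of both signs. At one of these fixed points, a homogeneous section of $L^k$ which does not vanish there has $2H$-weight at most $-k$. Such sections exist for large $k$, and they have non-positive degree for $E+2H$. This contradiction shows that $H=0$.
\end{proof}

\begin{thebibliography}{BBEGZ}
\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
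\bibitem[BD]{BD} R. Bielawski, A. Dancer, \emph{The geometry and topology of toric hyperk\"ahler manifolds}, Comm. Anal. Geom. 8 (2000).
\bibitem[Bea]{Bea} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).
\bibitem[Bel]{Bel} G. Bellamy, \emph{Coulomb branches have symplectic singularities}, Lett. Math. Phys. 113 (2023).
\bibitem[BF]{BF} R. Bielawski, L. Foscolo, \emph{Hypertoric varieties, $W$-Hilbert schemes, and Coulomb branches}, preprint (2023).
\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem[BG]{BG} C. Boyer, K. Galicki, \emph{Sasakian geometry}, Oxford University Press, 2008.
\bibitem[BPW]{BPW} T. Braden, N. Proudfoot, B. Webster, \emph{Quantizations of conical symplectic resolutions I}, Ast\'erisque 384 (2016).
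\bibitem[CS]{CS} T. Collins, G. Sz\'ekelyhidi, \emph{Sasaki--Einstein metrics and K-stability}, Geom. Topol. 23 (2019).
\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.
\bibitem[DFPY]{DFPY} M. Dedushenko, Y. Fan, S. Pufu, R. Yacoby, \emph{Coulomb branch quantization and abelianized monopole bubbling}, J. High Energy Phys. (2019).
\bibitem[DGP]{DGP} S. Druel, H. Guenancia, M. P\u aun, \emph{A decomposition theorem for $\mathbb Q$-Fano K\"ahler--Einstein varieties}, C. R. Math. 362 (2024).
\bibitem[GGK]{GGK} D. Greb, H. Guenancia, S. Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. 23 (2019).
\bibitem[GO]{GO} D. Gaiotto, T. Okazaki, \emph{Sphere correlation functions and Verma modules}, J. High Energy Phys. (2020).
\bibitem[HKLR]{HKLR} N. Hitchin, A. Karlhede, U. Lindstr\"om, M. Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. 108 (1987).
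\bibitem[Ka1]{Ka1} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
\bibitem[Ka2]{Ka2} D. Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008).
\bibitem[Keb]{Keb} S. Kebekus, \emph{Pull-back morphisms for reflexive differential forms}, Adv. Math. 245 (2013).
\bibitem[Kr]{Kr} P. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).
\bibitem[LeB]{LeB} C. LeBrun, \emph{Fano manifolds, contact structures, and quaternionic geometry}, Internat. J. Math. 6 (1995).
\bibitem[Li]{Li} C. Li, \emph{Notes on weighted K\"ahler--Ricci solitons and application to Ricci-flat K\"ahler cone metrics}, arXiv:2107.02088.
\bibitem[LS]{LS} C. LeBrun, S. Salamon, \emph{Strong rigidity of positive quaternion-K\"ahler manifolds}, Invent. Math. 118 (1994).
\bibitem[LWX]{LWX} C. Li, X. Wang, C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).
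\bibitem[LX]{LX} C. Li, C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).
\bibitem[Na]{Na} Y. Namikawa, \emph{Extension of $2$-forms and symplectic varieties}, J. Reine Angew. Math. 539 (2001).
\bibitem[Ng]{Ng} T.-T. Nghiem, \emph{On the regularity of conical Calabi--Yau potentials}, Ann. Polon. Math. (2023).
\bibitem[NO]{NO} Y. Namikawa, Y. Odaka, \emph{Canonical torus action on symplectic singularities}, preprint (2025).
\bibitem[NT]{NT} H. Nakajima, Y. Takayama, \emph{Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type $A$}, Selecta Math. 23 (2017).
\bibitem[Web]{Web} B. Webster, \emph{Gelfand--Tsetlin modules in the Coulomb context}, arXiv:1904.05415.
\bibitem[XZ1]{XZ1} C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).
\bibitem[XZ2]{XZ2} C. Xu, Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).
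\bibitem[XZ3]{XZ3} C. Xu, Z. Zhuang, preprint on stable degeneration, non-degenerate forms and Kaledin's conjecture (2026).
\end{thebibliography}
\end{document}
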